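# Exponential Stretch for Fully Dynamic Distance Oracles: Upper and Lower Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A central goal in dynamic graph algorithms is a fully dynamic distance oracle with the Thorup–Zwick trade-off: stretch $2k-1$ and time $n^{1/k}$ per operation. We give an oracle with stretch $2^{O(k)}$, improving the previous bound of $k^{O(k)}$. We then show that exponential stretch is necessary for combinatorial algorithms: under the Boolean matrix multiplication hypothesis, they need stretch $3^{\lfloor k/3\rfloor}$. For arbitrary algorithms we prove a lower bound of $2^{\Omega(\sqrt k)}$, assuming that a planted triangle problem needs polynomially superlinear time. Both lower bounds hold for one fixed pair of vertices in an unweighted graph of maximum degree three.

## 1. Introduction

A fully dynamic distance oracle maintains an undirected $n$-vertex graph under edge insertions and deletions. Edge lengths are integers in $[1,W]$, where $W=\mathrm{poly}(n)$. The oracle has *stretch* $\alpha$ if it answers a query $(u,v)$ with a value in $[d(u,v),\alpha\, d(u,v)]$.

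### Previous results

Thorup and Zwick [TZ05] obtain stretch $2k-1$ in static graphs after $O(kmn^{1/k})$ preprocessing. Chechik [Che18] nearly matches this when there are only deletions. The fully dynamic bounds are much weaker.

| Source | Stretch | Update time | Guarantee |
|---|---|---|---|
| [KMP24], [KMZ24] | $n^{o(1)}$ | $n^{o(1)}$ | deterministic |
| [CZ23] | $(\log\log n)^{2^{O(k^3)}}$ | $O(n^{1/k})$ | deterministic, amortized |
| [HLS24] | $2^{\mathrm{poly}(k)}$ | $O(n^{1/k})$ | deterministic, worst case |
| [FGNS23] | $k^{O(k)}$ | $\tilde O(n^{1/k})$ | oblivious adversary, amortized |
| **Theorem 1** | $2^{O(k)}$ | $O(n^{1/k})$ | oblivious adversary, amortized |

These algorithms are recursive, and their stretch compounds from level to level. It was not known whether this is avoidable. Haeupler, Long and Saranurak [HLS24] call a fully dynamic oracle with stretch $2k-1$ and update time $O(n^{1/k})$ one of the "overarching goals" of the area.

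Known lower bounds are consistent with that goal. The OMv hypothesis gives hardness for stretch below 3 [HKNS15, HPS22]. Short-cycle removal gives a stretch lower bound linear in $k$ [ABKZ22, ABF23, JX23]. That bound rests on the 3SUM or APSP hypothesis, and both have since been refuted [AV26].

### New results

**Theorem 1.** For every constant $k$ there is a fully dynamic distance oracle with stretch $2^{O(k)}$ and expected amortized update and query time $O(n^{1/k})$, starting from the empty graph. Its answers are always correct. The time bound holds against an oblivious adversary.

Our lower bounds concern an easier problem, *dynamic $s$–$t$ distance*. The graph is unweighted with maximum degree 3, and every query asks about the same pair $s,t$. An algorithm has *cost* $\kappa(n)$ if, for every fixed initial graph and fixed sequence of $q$ operations,

- each answer is correct with probability at least $2/3$, and
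- the expected total time is $n^{O(1)}+q\,\kappa(n)$.

The algorithm may even see the whole sequence in advance.

The BMM hypothesis says that no combinatorial algorithm multiplies $N\times N$ Boolean matrices in time $N^{3-\Omega(1)}$. Equivalently, none detects a triangle in an $N$-vertex graph in that time [VW18]. As usual, "combinatorial" is an informal term that excludes Strassen-like methods. It covers all algorithms in the table.

**Theorem 2.** Let $j\ge1$, $\alpha<3^j$ and $\varepsilon<1/(3j-1)$ be constants, with $j$ an integer. An algorithm for dynamic $s$–$t$ distance with stretch $\alpha$ and cost $O(n^\varepsilon)$ yields, by a combinatorial reduction, triangle detection in time $N^{3-\Omega(1)}$.

Hence, under the BMM hypothesis, a combinatorial algorithm with cost $n^{1/k+o(1)}$ has stretch at least $3^{\lfloor k/3\rfloor}$.

This exceeds $2k-1$ for every $k\ge9$. Together with Theorem 1, it shows that **the optimal stretch of combinatorial algorithms is $2^{\Theta(k)}$** under the BMM hypothesis. It also separates the fully dynamic problem exponentially from the decremental one.

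For arbitrary algorithms we use an assumption that tolerates polynomial speedups over brute force. An *instance of size $b$* is a tripartite graph with at most $b$ edges, whose parts $A,X,Y$ are copies of $[b]$.

**Hypothesis P.** There are $\delta>0$ and polynomial-time samplable distributions $\mathcal N_b$ and $\mathcal Y_b$ on instances of size $b$, with no triangle and exactly one triangle respectively, such that the following holds for every polynomial $K=K(b)$. Draw $K$ independent instances, one at a uniformly random index from $\mathcal Y_b$ and the rest from $\mathcal N_b$. No algorithm with expected time $O(Kb^{1+\delta})$ finds the triangle with probability $\Omega(1)$.

This is an average-case version of the conjecture that triangle detection needs time $m^{1+\delta}$ [AV14], in the "list-hard" form of [LLV19]. One hard pair of distributions suffices. A natural candidate starts from a random tripartite graph of small polynomial degree and deletes every edge lying on a triangle. For $\mathcal Y_b$, one triangle is spared.

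**Theorem 3.** Under Hypothesis P, every algorithm for dynamic $s$–$t$ distance with cost $O(n^{1/k})$ has stretch $2^{\Omega(\sqrt k)}$.

**Scope.** Theorem 1 is unconditional, but it does not improve the deterministic bound of [HLS24]. Hypothesis P is introduced here, and we do not derive it from a standard worst-case hypothesis. For non-combinatorial algorithms, a gap remains between $\sqrt k$ and $k$ in the exponent.

## 2. The algorithm

Following [FGNS23], we stack decremental hub labelings. Two new ingredients control the losses.

1. Vertex ranks are inherited from one level to the next. A level loses more than a constant factor in stretch only by moving to a hub of higher rank. These losses telescope.
2. A label gains entries at only polylogarithmically many moments. At such a moment we reinsert the original edge that uses the label. This keeps the label size from multiplying the update time at every level.

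Fix $k$ and let $n$ be large. Put $T=\lceil n^{1/k}\rceil$, $L=2k$ and $\Lambda=64^{3k}nW$. In this section $\tilde O$ hides powers of $\log n$ that depend on $k$. We obtain stretch $64^{3k}$ and time $T^3n^{o(1)}$. Replacing $k$ by $4k$ then gives Theorem 1.

We use one external result.

**Fact ([BGS21]).** In an undirected $m$-edge graph with lengths in $[1,W]$ undergoing deletions, one can deterministically and explicitly maintain 2-approximate distances from a fixed source in total time $m^{1+o(1)}\log W$.

Taking running maxima makes the estimates nondecreasing. Source sets and parallel edges are handled by contraction and subdivision.

### 2.1 A decremental structure

Let $H$ be a multigraph on a subset of $V$, initially without isolated vertices. It has $m=\mathrm{poly}(n)$ edges with polynomially bounded positive integer lengths, and it undergoes a fixed sequence of deletions.

**Raising ranks.** Given a rank function $\rho':V\to\mathbb N$, set $X_0=V(H)$ and
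$$X_{i+1}=\{v\in V(H):\rho'(v)\ge i+1\}\cup S_{i+1},$$
where $S_{i+1}$ is a uniformly random subset of $X_i$ of size $\lfloor |X_i|/T\rfloor$. Define $\rho(v)=\max\{i:v\in X_i\}$ on $V(H)$, and $\rho=\rho'$ elsewhere. Then $\rho\ge\rho'$.

We apply this step at most $L$ times in succession, starting from $\rho_0\equiv0$. Let $a_{l,i}$ count the vertices of rank at least $i$ after $l$ steps. Then
$$a_{l,i+1}\le a_{l-1,i+1}+a_{l,i}/T,$$
so $a_{l,i}\le2^{l+i}n/T^i$ by induction. Thus all ranks are at most $k$, and $X_{k+1}=\emptyset$.

**Lemma 4.** We can maintain lists $P(v)\subseteq M(v)$ for $v\in V(H)$. Their entries are pairs $(w,a)$, with $w\in V(H)$ and $a$ a positive integer of size $O(\Lambda)$. They satisfy the following.

(a) If $(w,a)\in M(v)$, then $d_H(v,w)\le a$.

(b) Suppose a $u$–$v$ walk of length at most $D$ visits $z$, where $1\le D\le\Lambda$. Then there are $(w,a)\in P(u)$ and $(w,a')\in M(v)$ with
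$$\rho(w)\ge\rho'(z),\qquad a+a'\le20\cdot64^{\rho(w)-\rho'(z)}D.$$

(c) $|P(v)|=\tilde O(1)$. The structure declares certain moments to be *renewals* of $v$. Between renewals, $P(v)$ is constant and $M(v)$ only loses entries.

(d) With high probability, each $v$ has $\tilde O(1)$ renewals, only $\tilde O(T)$ entries are ever added to $M(v)$, and the total time is $mTn^{o(1)}$.

*Proof.* Write $d=d_H$. A *scale* is a power of two between $1$ and $8\cdot64^k\Lambda$. Using the Fact, maintain nondecreasing estimates
$$d(v,X_i)\le\pi_i(v)\le2d(v,X_i).$$

*Clusters.* We create clusters lazily, as in [HKN18]. Let $w$ have rank $i$ and let $r$ be a scale. At the first moment when $\pi_{i+1}(w)>4r$, compute the ball $B(w,r)$. Start the algorithm of the Fact from $w$ in the subgraph induced by that ball. Let $C(w,r)$ be the set of vertices whose estimate is at most $2r$. From then on $C(w,r)$ only shrinks, and the current balls satisfy
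$$B(w,r)\subseteq C(w,r)\subseteq B(w,2r).$$

*Lists.* Call $(v,i,r)$ *open* once $\pi_{i+1}(v)>12r$. If it is open, let
$$M_{i,r}(v)=\{w:\rho(w)=i,\ v\in C(w,r)\}.$$
Otherwise this set is empty. The list $M(v)$ contains $(w,2r)$ for every $w\in M_{i,r}(v)$, over all $i$ and $r$.

Fix an independent random ordering of $V(H)$. The list $P(v)$ contains $(w,2r)$ for the first element $w$ of each nonempty $M_{i,r}(v)$. A renewal of $v$ occurs when some $(v,i,r)$ opens or $P(v)$ changes. Property (a) is immediate.

*Property (c).* There are $\tilde O(1)$ pairs $(i,r)$, which bounds $|P(v)|$. When $(v,i,r)$ opens, we have $d(v,X_{i+1})>6r$. Suppose $w\in M_{i,r}(v)$ at some later time. Distances only increase, so at the opening time $d(v,w)\le2r$, and hence $d(w,X_{i+1})>4r$. Thus $C(w,r)$ already existed and contained $v$. So $M_{i,r}(v)$ only shrinks after it opens.

*Property (b).* Let $i_0=\rho'(z)$, let $r_{i_0}$ be the power of two in $[D,2D)$, and put $r_i=64^{i-i_0}r_{i_0}$. We have $d(u,X_{i_0})\le r_{i_0}$. Take the largest $i\ge i_0$ with $d(u,X_i)\le r_i$, and write $r=r_i$. Then $d(u,X_{i+1})>64r$, so $(u,i,r)$ is open.

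The vertex of $X_i$ nearest to $u$ has rank exactly $i$ and is more than $63r$ from $X_{i+1}$. Its cluster at scale $r$ therefore exists and contains $u$. So $M_{i,r}(u)$ is nonempty, and some $w$ of rank $i$ has $(w,2r)\in P(u)$. Now
$$d(v,w)\le3r,\qquad d(w,X_{i+1})>62r,\qquad d(v,X_{i+1})>63r.$$
Hence $C(w,4r)$ exists and contains $v$, and $(v,i,4r)$ is open. So $(w,8r)\in M(v)$. Finally, $2r+8r\le20\cdot64^{i-i_0}D$.

*Property (d).* Fix $v,i,r$ and condition on $X_i$. Over time, the sets $B(v,r)\cap X_i$ form a decreasing chain independent of $S_{i+1}$. For a large constant $c$, with high probability $S_{i+1}$ meets the last set in this chain of size more than $cT\log n$, if there is one. So at the first time $t_0$ when $B(v,r)$ misses $X_{i+1}$, that ball contains at most $cT\log n$ vertices of $X_i$.

Suppose $v$ lies in the initial ball of $C(w,r)$, where $\rho(w)=i$. When this cluster is created, $d(w,X_{i+1})>2r$, and so $d(v,X_{i+1})>r$. The creation time is therefore at least $t_0$, and $w$ is one of those $cT\log n$ vertices. Thus every vertex lies in $\tilde O(T)$ initial balls in total. This bounds the list additions. Summing the volumes of the initial balls bounds the running time.

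Finally, the decreasing chain $M_{i,r}(v)$ is independent of the random ordering. List its elements in reverse order of removal. The first element of $M_{i,r}(v)$ is always a prefix minimum of this list. A random permutation has $O(\log n)$ prefix minima with high probability. This bounds the renewals. ∎

### 2.2 Levels and labels

We partition the current edges into $E_1,\dots,E_L$, with $|E_l|\le c_l:=T^{L-l+1}$. Note that $c_1\ge n^2$. Let $G_l=(V,E_1\cup\dots\cup E_l)$.

Level $l$ runs Lemma 4 on a graph $H_l$ defined below. It raises the ranks $\rho_{l-1}$ to $\rho_l$, storing new ranks only on $V(H_l)$. Write $P^l(h)$ and $M^l(h)$ for its lists, taken to be empty if $h\notin V(H_l)$.

Every $u\in V$ has implicit *labels*. They are $P_0(u)=M_0(u)=\{(u,0)\}$ and
$$P_l(u)=P_{l-1}(u)\cup\{(w,a+r):(h,a)\in P_{l-1}(u),\ (w,r)\in P^l(h)\},$$
$$M_l(u)=M_{l-1}(u)\cup\{(w,a+r):(h,a)\in P_{l-1}(u),\ (w,r)\in M^l(h)\}.$$
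Both formulas extend only the short label $P_{l-1}(u)$. Hence $P_l(u)\subseteq M_l(u)$ and $|P_l(u)|=\tilde O(1)$. When Lemma 4(d) holds, $|M_l(u)|=\tilde O(T)$, and the labels of $u$ can be computed in time $\tilde O(T)$.

**Invariant.** For each $e=xy\in E_l$, the graph $H_l$ contains

- the edge $e$;
- an edge $xh$ of length $a$ for every $(h,a)\in M_{l-1}(x)$ with $h\ne x$;
- the corresponding edges for $y$.

Each $e$ owns its own copies of these edges, and $H_l$ has no other edges.

A query $(u,v)$ returns
$$\min\{a+a':(w,a)\in P_L(u),\ (w,a')\in M_L(v)\},$$
where $\min\emptyset=\infty$. By induction and Lemma 4(a), every $(w,a)\in M_l(u)$ has $d_{G_l}(u,w)\le a$. So the answer is never too small. The next lemma bounds the stretch by $64^{L+k}=64^{3k}$.

**Lemma 5.** If $u$ and $v$ are connected in $G_l$, there are $(w,a)\in P_l(u)$ and $(w,a')\in M_l(v)$ with
$$a+a'\le64^{\,l+\rho_l(w)}\,d_{G_l}(u,v).$$

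*Proof.* For $l=0$ we have $u=v$. For $l\ge1$, take a shortest path in $G_l$. If it avoids $E_l$, use the induction hypothesis and $\rho_l\ge\rho_{l-1}$.

Otherwise, removing its $E_l$-edges leaves segments in $G_{l-1}$, some of which may be single vertices. Apply the induction hypothesis to the two ends of each segment, obtaining hubs $h_0,\dots,h_q$. Use the $P$-label at $u$ for the first segment and the $P$-label at $v$ for the last. This gives $(h_0,a)\in P_{l-1}(u)$ and $(h_q,a')\in P_{l-1}(v)$.

Every other segment end is an endpoint of an $E_l$-edge. By the invariant, $H_l$ therefore contains a walk from $h_0$ to $h_q$ through all the hubs. Let $z$ be the hub with the largest $\rho_{l-1}$. The length of the walk plus $a+a'$ is at most
$$D=64^{\,l-1+\rho_{l-1}(z)}d_{G_l}(u,v)\in[1,\Lambda].$$
Apply Lemma 4(b) to this walk. It gives a vertex $w$ with entries in $P_l(u)$ and $M_l(v)$ whose sum is at most
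$$D+20\cdot64^{\rho_l(w)-\rho_{l-1}(z)}D\le64^{\,l+\rho_l(w)}d_{G_l}(u,v).\qquad∎$$

### 2.3 Updates

Let $s_l(x)$ be the sum, over $(h,a)\in P_{l-1}(x)$, of the number of renewals of $h$ so far in the current level-$l$ structure. Induction on $l$ with Lemma 4(c) gives the following.

**Observation 6.** Take two times between which no level below $l$ is rebuilt, and suppose $s_1(x),\dots,s_{l-1}(x)$ agree at both times. Then $P_{l-1}(x)$ is unchanged and $M_{l-1}(x)$ has only lost entries. If level $l$ is not rebuilt either, then $s_l(x)$ has not decreased.

An update is processed as follows.

1. Let the pool $Z$ contain the inserted edge, if there is one.
2. For $l=1,\dots,L$ in order:
   - Remove the deleted edge from $E_l$ if it is there.
   - *Evict* from $E_l$ to $Z$ every edge $xy$ for which some $s_p(x)$ or $s_p(y)$ with $p<l$ has changed.
   - Restore the invariant for $H_l$. By Observation 6, this needs only deletions.
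3. If $Z\ne\emptyset$, take the largest $l$ with $|Z|+\sum_{p\ge l}|E_p|\le c_l$. Put all these edges in $E_l$, leaving the higher levels empty. Rebuild levels $l,\dots,L$ with fresh randomness.

Every $n^2$ operations we restart from scratch and reinsert the current edges.

**Lemma 4 applies.** Condition on the state just before a level-$l$ structure is built. Its deletion sequence is then determined by the input sequence and the structures below it. Its own random bits affect only when it is discarded. For the analysis, we may continue the sequence as though no level at most $l$ were rebuilt.

A union bound now gives Lemma 4(d) for all structures between two restarts. The time is polynomial even when (d) fails, so failures contribute negligibly to the expectation. We may therefore assume $s_l(x)\le Q=\tilde O(1)$ throughout.

**Lemma 7.** Each edge is evicted or merged into a lower level $\tilde O(1)$ times between restarts.

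*Proof.* Give an edge $xy\in E_l$ the following key with $L$ coordinates:
$$\big(s_1(x)+s_1(y),\ \dots,\ s_{l-1}(x)+s_{l-1}(y),\ \infty,\dots,\infty\big).$$
The key is unchanged by an update that does not move the edge. We show that every move increases it lexicographically.

If the edge is merged into level $l^*<l$, the coordinates before $l^*$ are unchanged and coordinate $l^*$ becomes infinite.

Suppose the edge is evicted and lands in level $l^*$. Let $p$ be the first index at which a counter of $x$ or $y$ changed in Step 2. By Observation 6, the sum $s_p(x)+s_p(y)$ increased. If $l^*>p$, the key first differs in coordinate $p$, where it increases. If $l^*\le p$, it first differs in coordinate $l^*$, which becomes infinite.

There are at most $(2Q+2)^L=\tilde O(1)$ keys. ∎

**Running time.** The graph $H_l$ starts with $\tilde O(c_lT)$ edges. So Lemma 4 costs $c_lT^2n^{o(1)}$ over the life of one level-$l$ structure.

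To implement Step 2, each edge of $E_l$ subscribes to the $\tilde O(1)$ lower-level lists and renewal counters that determine its endpoints' labels. This collection stays fixed until the edge is evicted or its level is rebuilt. It undergoes $\tilde O(T)$ changes, and after each change we recompute the labels in time $\tilde O(T)$. This costs another $\tilde O(c_lT^2)$.

A rebuild at level $l$ moves or inserts at least $c_l/T$ edges. For $l<L$ this follows from the maximality of $l$, and for $l=L$ from $Z\ne\emptyset$. By Lemma 7, the amortized update time is $T^3n^{o(1)}$. Queries take time $\tilde O(T)$. This proves Theorem 1. ∎

## 3. A recursive gadget

Both lower bounds take the standard triangle gadget [AV14, HKNS15] and substitute copies of it into its own edges. A *switch* is an edge of length zero that is *on* when present. Only switches are updated.

Fix $b$, a depth $j$, and multiplicities $\sigma_1,\dots,\sigma_j$. Define the following two-terminal networks.

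- A *level-$(j+1)$ bundle* is one edge of length 1.
- A *level-$l$ gadget* has terminals $s,t$ and inner vertices $x_1,\dots,x_b,y_1,\dots,y_b$. It has *terminal switches* $sx_p$ and $y_qt$. Each pair $x_p,y_q$ is joined by a *slot*, which is a switch in series with a private level-$(l+1)$ bundle.
- A *level-$l$ bundle*, for $l\le j$, consists of $\sigma_l$ level-$l$ gadgets in parallel.

The whole network is a level-1 bundle. The *length* of a network is the distance between its terminals. Slot $(p,q)$ is *hit* if its own switch, $sx_p$ and $y_qt$ are all on. A *full chain* is a nested sequence of hit slots, one at each level.

**(G1)** A full chain gives an $s$–$t$ path with $3j$ switches and one unit edge.

**(G2)** If no slot of a gadget is hit, every simple path between its terminals crosses at least three distinct slots of that gadget.

For (G2), note that the path goes from the $x$-side to the $y$-side, so it crosses an odd number of slots. If it crossed only one, that slot would be hit.

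**Removing weights and high degrees.** Let $\nu$ be the size of the network with all switches on. Replace each vertex by a balanced binary tree with one leaf for each potential incident edge. Switches become ordinary edges. Unit edges become paths of $\lambda=\lceil\log^3\nu\rceil$ edges.

The resulting graph is unweighted, has maximum degree 3, and has $n=\tilde O(\nu)$ vertices. A full chain gives distance at most $\lambda+O(j\log\nu)=(1+o(1))\lambda$. If the original network has length at least $D$, the new distance is at least $D\lambda$.

Say that the oracle answers **near** if its estimate is below $D\lambda$. Suppose its stretch is at most $(1-\Omega(1))D$. Then it answers near

- with probability at least $2/3$ if there is a full chain;
- with probability at most $1/3$ if the network has length at least $D$.

## 4. Proof of Theorem 2

The difficulty is to make the hits at different levels line up. We arrange for every level to detect the *same* triangle, each by examining a different digit of its vertex names.

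We may assume the input graph is tripartite with parts $A,X,Y$ of size $N$. Put $b=\lfloor N^{\theta/j}\rfloor$ for a small constant $\theta>0$. Splitting each part into blocks gives $O(N^3/b^{3j})$ subproblems, each with parts identified with $[b]^j$. We process them one after another on a single network, with $\sigma_1=1$ and $\sigma_l=b$ for $l\ge2$. Thus $n=\tilde O(b^{3j-1})$.

Write a triple of vertices as $w=(w_1,\dots,w_j)$, where $w_l=(a_l,x_l,y_l)$ collects their $l$-th digits. Give each level-$l$ gadget an address $(w_1,\dots,w_{l-1})$. Here $w_i$ means "the $a_i$-th gadget in slot $(x_i,y_i)$."

A level-$l$ gadget $g$, together with a suffix $(w_{l+1},\dots,w_j)$, fixes all digits except the $l$-th. It therefore determines an induced subgraph $I_g$ with $b$ vertices in each part. For each subproblem we call the following procedure with $l=j$ and an empty suffix.

**Scan**$(l;\,w_{l+1},\dots,w_j)$:

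1. In every level-$l$ gadget $g$, set the slot switches to the $XY$-edges of $I_g$.
2. For each $a\in[b]$:
   - In every level-$l$ gadget $g$, set the terminal switches to the neighbors of $a$ in $I_g$.
   - If $l=1$, query the oracle. Otherwise call **Scan**$(l-1;\,(a,x,y),w_{l+1},\dots,w_j)$ for every $(x,y)\in[b]^2$.

**Correctness.** At a query, every hit slot exhibits a triangle. If the subproblem is triangle-free, (G2) and induction on the level show that the length is at least $3^j$ at every query.

Suppose $w$ is a triangle. Consider the query reached by choosing $w_j,\dots,w_2$ and then $a_1$. For every $l$, the gadget with address $(w_1,\dots,w_{l-1})$ has its slot $(x_l,y_l)$ hit. These slots form a full chain.

Take $D=3^j$. Running $O(\log N)$ independent copies of the oracle and taking majorities detects a triangle with high probability.

**Time.** One subproblem makes $b^{3(j-l)}$ calls at level $l$. Each call makes $O(b^2)$ updates in each of $b^{3(l-1)}$ gadgets. So a subproblem uses $O(jb^{3j-1})$ operations, and the whole reduction uses $O(jN^3/b)$.

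Choose $\theta$ small enough that the oracle's additive $n^{O(1)}$ term is at most $N^2$. The total time is
$$\tilde O\big(N^2+N^3\kappa(n)/b\big).\tag{1}$$
If $\kappa(n)=O(n^\varepsilon)$ with $(3j-1)\varepsilon<1$, this is $N^{3-\Omega(1)}$. Taking $j=\lfloor k/3\rfloor$ gives the second statement of the theorem. ∎

The proof has two further consequences.

**Polylogarithmic oracles.** Suppose both stretch and cost are polylogarithmic. Take $j=O(\log\log N)$ with $3^j\ge2\alpha(n)$. Then (1) gives triangle detection in time $N^{3-\Omega(1/\log\log N)}$. For comparison, the combinatorial algorithm of [AFKLM24] takes time $N^3/2^{\Omega(\log^{1/7}N)}$.

**Partially dynamic algorithms.** Theorem 2 also holds for insertion-only and deletion-only algorithms with worst-case time bounds. Start with all switches off, or all on, respectively. **Scan** withdraws its switch settings in last-in-first-out order, so they can be undone by restoring memory. Under the BMM hypothesis, the trade-off of [Che18] therefore cannot be deamortized combinatorially.

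## 5. Proof of Theorem 3

Now the levels hold unrelated instances. We insert *decoys*, which are instances whose triangles we know. A chain of decoys leads to a bundle of unknown instances, and the oracle's answer serves as a test of that bundle.

Let $c\ge2$ be an integer such that sampling from $\mathcal Y_b$ and finding the triangle takes time $O(b^c)$. By randomly relabeling each instance, we may assume that the triangle of $\mathcal Y_b$ is uniform in $[b]^3$. Fix $j$ and put
$$F_l=b^{c+6l},\qquad \sigma_1=F_1,\qquad \sigma_l=F_l/b^2\ \ (l\ge2),\qquad B_l=F_1\cdots F_l.$$

There are $B_l$ gadgets at level $l$. A *family* is either the set of level-1 gadgets or the set of all children of one gadget. A level-$l$ family has $F_l$ members. Every $\sigma_l$ is at least $b^6$. Also $n=\tilde O(b^2B_j)\le b^{Cj^2}$ for large $b$, where $C$ depends only on $c$.

Suppose an oracle has constant stretch $\alpha<2^j$ and cost $O(n^{\delta/(2Cj^2)})$, which is $O(b^{\delta/2})$. We refute Hypothesis P. Taking $j=\lfloor\sqrt{\delta k/(2C)}\rfloor$ then proves the theorem. We use the threshold $D=2^j$.

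### 5.1 A run

A *run* uses a fresh copy of the oracle for $Q$ steps, with one query per step. Here $Q\ge bB_j$ is a fixed power of $b$, large enough to dominate $n$ and the oracle's additive $n^{O(1)}$ term.

For level $l$, divide the steps into *rounds* of $B_l$ steps, and group these into *phases* of $b$ rounds. Each level-$l$ phase lies inside one level-$(l+1)$ round. A *position* is a gadget together with one phase of its level. Each level has $Q/b$ positions, so there are $U=jQ/b$ in total.

The input to a run is one instance for each position. Independently for each family and each of its phases, with probability $1/b$ we choose a uniformly random member and overwrite its instance with a fresh sample from $\mathcal Y_b$. These samples are the decoys.

During a phase, a gadget's slot switches encode the $XY$-edges of its instance. During round $a$ of the phase, its terminal switches encode the neighbors of $a\in A$. This takes $O(b)$ updates per position. There are at most $U/F_1$ decoys to sample. So a run takes expected time $O(Ub^{1+\delta/2})$.

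A gadget *points to* slot $(p,q)$ at a step if it holds a decoy with triangle $(a,p,q)$, where $a$ is its current round. For a fixed level-$l$ gadget, slot and step, this has probability
$$w_l=1/(b^4F_l).$$
Such events are independent across levels and across phases.

A level-$i$ bundle is *reached* at a step if each of the $i-1$ gadgets enclosing it points to the slot enclosing it. This has probability $r_i=w_1\cdots w_{i-1}$. We know the decoys, so we can list the reached bundles in time $O(j)$ per step.

Call a run *null* if its inputs are independent samples from $\mathcal N_b$. For $1\le i\le j+1$, let $p_i$ be the average, over level-$i$ bundles $\beta$ and steps $\tau$, of
$$\Pr[\text{near at }\tau\mid\beta\text{ is reached at }\tau]$$
in a null run.

**Lemma 8.** $p_1\le1/3+1/b$ and $p_{j+1}\ge2/3$.

*Proof.* Reaching a level-$(j+1)$ bundle gives a full chain, which proves the second bound.

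For the first, we claim that a level-$l$ gadget not holding a decoy has length at least $2^{j-l+1}$. By (G2), each path through it crosses three slots. Its children include at most one decoy. By induction, at least two of those slots have length at least $2^{j-l}$, which proves the claim.

With probability $1-1/b$ there is no decoy at level 1. The network then has length at least $2^j$. ∎

### 5.2 Scores

Fix a level-$i$ bundle, with $i\le j$, and a level-$i$ round. Let $J$ count the steps of the round at which the bundle is reached. Let $J'\le J$ count those at which the answer is also near. The *score* of this bundle and round is
$$\min\{1,\ J'/(r_iB_i)\}.$$

**Lemma 9.** For any input, truncation at 1 lowers the expected score by $O(b^{-1/2})$.

*Proof.* The variable $J/(r_iB_i)$ has mean 1 and does not depend on the input. It suffices to show that its variance is $O(1/b)$. For $i=1$ it is constant.

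Consider two steps of the round. If they lie in different level-$(i-1)$ phases, their reaching events are independent. Otherwise let $u<i$ be the least level at which they share a phase. Such pairs form at most a $bB_u/B_i$ fraction of all ordered pairs. Their joint reaching probability is at most $r_ir_u$, because the levels below $u$ are independent at the two steps. The variance is therefore at most
$$\sum_{u<i}\frac{bB_u}{B_i}\cdot\frac{r_u}{r_i}
=\sum_{u<i}b^{1+4(i-u)}\frac{F_u}{F_i}
=\sum_{u<i}b^{1-2(i-u)}=O(1/b).\qquad∎$$

For a position $x$ and $a\in[b]$, let $S_{x,a}$ be the score of the bundle containing $x$'s gadget in round $a$ of $x$'s phase. Define

- $f_{x,a}(Z)$, the expectation of $S_{x,a}$ when position $x$ receives $Z$ and all other inputs are independent samples from $\mathcal N_b$;
- $\mu_{x,a}$, the expectation of $S_{x,a}$ in a null run.

Put $\gamma=1/(8j)$.

**Lemma 10.** Let $x$ be a uniform position, let $I\sim\mathcal Y_b$, and let $a$ be the $A$-vertex of the triangle of $I$. For large $b$:

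(a) $\Pr[f_{x,a}(I)\ge\mu_{x,a}+\gamma]\ge\gamma$.

(b) For an independent $Z\sim\mathcal N_b$, $\ \Pr[f_{x,a}(Z)\ge\mu_{x,a}+\gamma/2]\le4\gamma^{-2}b^{-6}$.

*Proof.* (a) Condition on $x$ being at level $i$. Since $a$ is uniform, Lemma 9 gives $\mathbb E\,\mu_{x,a}=p_i\pm o(1)$.

Now put $I$ at $x$. Let $g$ be the gadget of $x$, let $e$ be the slot of $I$'s triangle, and let $\tau$ be a uniform step in round $a$ of $x$'s phase. Up to $o(1)$, the value $\mathbb E f_{x,a}(I)$ is the probability of near at $\tau$, given that $g$'s bundle is reached at $\tau$.

With probability $1-1/b$, independently of that reaching event, $g$'s family receives no decoy in this phase. Condition on this. The triple $(g,e,\tau)$ is uniform. Given the triple, the update sequence is distributed exactly as in a null run conditioned on $g$ pointing to $e$ at $\tau$. Conditioning also on $g$'s bundle being reached is then the same as conditioning on the bundle in slot $e$ being reached. Hence $\mathbb E f_{x,a}(I)\ge p_{i+1}-o(1)$.

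Every level has the same number of positions. Averaging over $i$ and applying Lemma 8,
$$\mathbb E[f_{x,a}(I)-\mu_{x,a}]\ge\frac{p_{j+1}-p_1}{j}-o(1)\ge2\gamma.$$
The difference is at most 1, so (a) follows.

(b) Fix a bundle, a phase and $a$. The corresponding $\sigma_i\ge b^6$ positions share one score $S\in[0,1]$. Their inputs $Z_x$ in a null run are independent. So the variables $\mathbb E[S\mid Z_x]-\mathbb E S$ are projections of $S$ onto mutually orthogonal subspaces, and
$$\sum_x\operatorname{Var}\big(f_{x,a}(Z_x)\big)\le\operatorname{Var}(S)\le1.$$
The average variance is at most $b^{-6}$. Chebyshev's inequality gives (b). ∎

### 5.3 Finding the planted triangle

Take a list of $K=U^3$ instances as in Hypothesis P, indexed by $[U]\times\mathbb Z_{U^2}$. Let $R=\lceil\log^2b\rceil$.

1. For each $h\in[R]$ and $y\in\mathbb Z_{U^2}$, perform a run in which position $x$ receives instance $(x,\,y+hx)$.
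2. For each $(x,a)$, rank the $U^2$ instances with first index $x$ by the average of $S_{x,a}$ over their $R$ runs. Search the top $\lceil U^2/b^3\rceil$ of them by brute force.

Step 1 takes expected time $\tilde O(Kb^{1+\delta/2})$. Step 2 takes time $\tilde O(Kb)$, since one brute-force search costs $O(b^2)$.

Any two runs share at most one instance, because $0<|(h-h')(x-x')|<U^2$ whenever $h\ne h'$ and $x\ne x'$.

Let the planted instance $I$ have first index $x$, and let $a$ be the $A$-vertex of its triangle. Consider any instance $Z$ with first index $x$, including $I$ itself. All other inputs to its $R$ runs are independent samples from $\mathcal N_b$. Given $Z$, its $R$ scores are therefore independent with mean $f_{x,a}(Z)$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ all these averages are within $\gamma/4$ of their means.

By Lemma 10(a), with probability at least $\gamma$ we have $f_{x,a}(I)\ge\mu_{x,a}+\gamma$. When both events hold, another instance $Z$ can tie or outrank $I$ only if $f_{x,a}(Z)\ge\mu_{x,a}+\gamma/2$. By Lemma 10(b), the expected number of such instances is $O(U^2/b^6)$. By Markov's inequality, there are fewer than $U^2/b^3$ of them with probability $1-o(1)$.

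So the algorithm finds the triangle with probability at least $\gamma-o(1)$, in expected time $O(Kb^{1+\delta})$. This contradicts Hypothesis P and proves Theorem 3. ∎
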